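\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}

\title{The second eigenvalue of stochastic matrices with exchangeable rows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Q$ be a bistochastic matrix of size $n$ with normalized Hilbert--Schmidt norm $\rho$, and let $M$ be a uniform permutation matrix. For very sparse $Q$, Bordenave, Qiu and Zhang bounded the second eigenvalue of $MQ$ by $(1+o(1))\rho$ and conjectured that this is sharp. We prove the conjecture, remove the sparsity assumption, and obtain polynomial error terms. For instance, if no entry of $Q$ exceeds $\rho$ and $\rho\ge n^{-1/2+\delta}$, then $|\lambda_2|=(1+O(n^{-c}))\rho$ with high probability. The results extend to stochastic matrices and apply to several models of random digraphs.
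\end{abstract}

\section{Introduction}

\subsection{Model and main result}

Fix $n\ge2$ and write $[n]=\{1,\dots,n\}$. Let $Q$ be a stochastic matrix of size $n$, so that its entries are non-negative and its rows sum to one. Let $\beta\ge1$ be its largest column sum; $Q$ is bistochastic exactly when $\beta=1$. Draw a permutation $\sigma$ of $[n]$ uniformly, put $M_{xy}=\one(\sigma(x)=y)$, and shuffle the rows of $Q$ by setting
$$P=MQ .$$
We list the eigenvalues of $P$ so that $1=\lambda_1\ge|\lambda_2|\ge\dots\ge|\lambda_n|$. Our aim is to compare $|\lambda_2|$ with
$$\|Q\|_{\HS}=\Big(\frac1n\sum_{x,y}Q_{xy}^2\Big)^{1/2}\in[n^{-1/2},1].$$

Bordenave, Qiu and Zhang \cite{BQZ} studied this model for bistochastic $Q$. Let $d$ be the largest number of non-zero entries in a row of $Q^\top Q$. For $0<\delta\le1$, let $q_\delta$ be the least possible value of the largest entry of $Q$ after fewer than $n^{1-\delta}$ columns have been discarded. With $\rho=\max(\|Q\|_{\HS},q_\delta)$ and $c_0<\delta$, their main theorem reads
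\begin{equation}\label{eq:BQZ}
\Pp\Big(|\lambda_2|\ge\Big(1+c_1\frac{\log d}{\sqrt{\log n}}\Big)\rho\Big)\le n^{-c_0}.
\end{equation}
The error term is small only if $\log d=o(\sqrt{\log n})$. In this range, and when $\rho=\|Q\|_{\HS}$, they conjectured that $|\lambda_2|\ge(1-o(1))\rho$ with high probability. Bordenave and Zhu \cite{BZ} recently proved such a lower bound for the directed configuration model, and left the case of a general $Q$ open.

Our estimates depend on a single small parameter. For $\|Q\|_{\HS}\le\rho\le1$, set
\begin{equation}\label{eq:kappa}
\kappa=\frac1{n\rho^2}\Big(\beta^2+\sum_{x,y}Q_{xy}^2\,\one(Q_{xy}>\rho)\Big)\ge\frac1n .
\end{equation}

\begin{theorem}\label{th:main}
There are absolute constants $c,C>0$ such that the following holds for every stochastic matrix $Q$ and every $\rho\in[\|Q\|_{\HS},1]$ with $\kappa\le1/3$.
\begin{enumerate}
\item[(i)] For $0<\eps\le1/2$,
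$$\Pp\big(|\lambda_2|\ge(1+\eps)\rho\big)\le\kappa\,\big(\eps^{-1}\log(1/\kappa)\big)^C .$$
\item[(ii)] If $\rho=\|Q\|_{\HS}$, then
$$\Pp\big(|\lambda_2|<(1-\kappa^c\log n)\rho\big)\le C\kappa^c .$$
\end{enumerate}
\end{theorem}

All entries of $Q$ may be non-zero. In the setting of \cite{BQZ}, the theorem sharpens \eqref{eq:BQZ} and proves the conjecture, for $d$ up to a power of $n$.

\begin{corollary}\label{cor:BQZ}
Let $0\le\delta'<\delta\le1$ and $0<c_0<\delta-\delta'$. There is $c_1>0$ such that, for $n$ large, every bistochastic $Q$ with $d\le n^{\delta'}$ satisfies
$$\Pp\big(|\lambda_2|\ge(1+n^{-c_1})\rho\big)\le n^{-c_0},\qquad \rho=\max(\|Q\|_{\HS},q_\delta).$$
If $\rho=\|Q\|_{\HS}$, then also $\Pp(|\lambda_2|\le(1-n^{-c_1})\rho)\le n^{-c_1}$.
\end{corollary}

Three examples show the role of $\kappa$. Let $J_k$ be the matrix of size $k$ with all entries $1/k$.
\begin{itemize}
\item If $Q=J_{n/2}\oplus J_{n/2}$ and $\rho=\|Q\|_{\HS}$, then $\kappa=1/2$. Here $\lambda_2$ is a rescaled hypergeometric variable and $\lambda_2/\rho$ has a non-degenerate Gaussian limit.
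\item If $Q=I_k\oplus J_{n-k}$ with $1\ll k\ll\sqrt n$, then $q_{1/2}\le\|Q\|_{\HS}\sim\sqrt{k/n}$. With high probability $\sigma([k])\cap[k]=\emptyset$, and then $|\lambda_2|=k/(n-k)\ll\|Q\|_{\HS}$. So the conjecture becomes false if its sparsity hypothesis is simply deleted.
\item If $Q=I_k\oplus J_2\oplus\dots\oplus J_2$ with $1\le k\le n/8$ and $\rho=3/4$, then $\sigma$ fixes a point of $[k]$ with probability at least $k/(2n)\ge\kappa/8$, and then $|\lambda_2|=1$. So the dependence on $\kappa$ in (i) is optimal up to the logarithm.
\end{itemize}
When $\|Q\|_{\HS}$ is bounded below, our condition on the large entries is exactly the right one for the upper bound.

\begin{theorem}\label{th:iff}
Consider a sequence of bistochastic matrices $Q$ of size $n\to\infty$ with $\rho=\|Q\|_{\HS}$ bounded away from zero. The following are equivalent.
\begin{enumerate}
\item[(i)] For every $\eps>0$, $\Pp(|\lambda_2|\ge(1+\eps)\rho)\to0$.
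\item[(ii)] For every $\eps>0$, only $o(n)$ entries of $Q$ exceed $(1+\eps)\rho$.
\end{enumerate}
\end{theorem}

A slightly weaker bound holds with no assumption at all.

\begin{theorem}\label{th:moment}
For every stochastic matrix $Q$ and $1\le k<n$,
$$\E|\lambda_2\cdots\lambda_{k+1}|^2\le(k+1)(1+1/k)^k\,\|Q\|_{\HS}^{2k}.$$
In particular, $\E|\lambda_2|^2\le4\|Q\|_{\HS}^2$.
\end{theorem}

We leave two questions open. Theorem \ref{th:main}(i) is informative as soon as $\kappa\to0$, but (ii) needs $\kappa$ to be below a negative power of $\log n$. The proof allows $\log n$ to be replaced by $\log(\operatorname{rank}Q)$, but we have not removed this factor. Also, we do not determine $|\lambda_2|$ when the entries above $\|Q\|_{\HS}$ carry a positive fraction of the norm.

\subsection{Random walks on random digraphs}

\begin{corollary}\label{cor:graphs}
For every $\delta>0$ there is $c>0$ such that, for $n$ large,
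$$\Pp\big(\big||\lambda_2|/\rho-1\big|>n^{-c}\big)\le n^{-c}$$
in each of the following models.
\begin{enumerate}
\item[(a)] $P=MQ$ for a bistochastic $Q$ with entries in $\{0,1/r\}$, or $P$ is uniform among all such matrices. Here $r\le n^{1-\delta}$ and $\rho=r^{-1/2}$.
\item[(b)] $P=\sum_{i=1}^rp_iM_i$, where the $M_i$ are independent uniform permutation matrices and $(p_i)$ is a probability vector. Here $r\le n^{1-\delta}$ and $\rho^2=\sum_ip_i^2$.
\item[(c)] $P$ is the transition matrix of simple random walk on the directed configuration model with $n$ edges, out-degrees $d_i^+$ and in-degrees $d_i^-$. Here $\rho^2=\frac1n\sum_id_i^-/d_i^+$, all degrees are at most $d_{\max}\le n^{1/2-\delta}$, and $\rho\min_id_i^+\ge1$.
\end{enumerate}
In model (a), we have $\sqrt r\,|\lambda_2|\le1+o(1)$ in probability whenever $r=o(n)$, and $\sqrt r\,|\lambda_2|\to1$ in probability whenever $r\le n/(\log n)^{C}$, for an absolute constant $C$.
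\end{corollary}

For bounded or slowly growing degrees, upper bounds in these models were obtained in \cite{Coste,BQZ,CLZ}. For uniform regular digraphs, a lower bound without a rate follows from the circular law \cite{Cook,LLTTY} when $r\to\infty$, and from the oriented Kesten--McKay law of He and Huang \cite{HH} when $r$ is fixed.

The closest result is that of Bordenave and Zhu \cite{BZ} on model (c). They prove the lower bound with any relative error much larger than $\log d_{\max}\cdot\log\log n/\log n$. They assume $\log d_{\max}=o(\log n/\log\log n)$ and a third moment condition on the degrees, and they note that their method adapts to (b). We know of no earlier polynomial rate, even for regular digraphs of fixed degree.

\subsection{Strategy of proof of Theorem \ref{th:main}}

We do not count paths. Following the approach of Bordenave, Chafa\"i and Garc\'ia-Zelada \cite{BCG}, used for permutations in \cite{CLZ}, we study
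$$f(z)=\prod_{i\ge2}(1-z\lambda_i/\rho).$$
Section \ref{sec:moment} computes the second moments of the coefficients of $f$ by Schur orthogonality. The analogous formula for Haar unitary matrices is in \cite{FK}, and the irreducibility of exterior powers was used for expected characteristic polynomials in \cite{HPS}. Theorem \ref{th:moment} then follows from Jensen's formula, as in \cite{MR}.

In Section \ref{sec:product} we reveal $\sigma$ one value at a time. Each step splits off a factor $1-\xi_m(z)$ from $f$, where $\xi_m$ is a martingale difference, and leaves a smaller problem of the same kind. This is reminiscent of the factorization of unitary characteristic polynomials in \cite{BHNY}.

Section \ref{sec:flow} contains the main work. We follow this recursion modulo $z^{T+1}$, for $T$ as large as a small power of $1/\kappa$. The covariance of $\xi_m$ obeys an explicitly solvable logistic equation. All errors are governed by its linearization, so they are amplified only by a power of $T$.

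In Section \ref{sec:end}, the upper bound follows because no factor vanishes in the unit disc. For the lower bound we show that $|\sum_{i\ge2}(\lambda_i/\rho)^t|\ge1$ for some $t>\sqrt T$. The idea of bounding $|\lambda_2|$ from below through trace fluctuations at powers $t\gg\log n$ appears in \cite{BZ}, where $t=o(\log^2n)$ is reached by the moment method.

Throughout, $c$ and $C$ are positive absolute constants which may change from line to line. The Frobenius norm is $\|\cdot\|_F$, and $\int$ is the average over the unit circle $|z|=1$.

\section{Second moment of the characteristic polynomial}\label{sec:moment}

\begin{lemma}\label{le:schur}
Let $B$ be a complex matrix of size $m\ge2$ whose rows and columns sum to zero, and let $M$ be a uniform permutation matrix of size $m$. Write $\det(I-zMB)=\sum_kc_kz^k$. Then $c_0=1$, $\E c_k\bar c_l=0$ for $k\ne l$, and
$$\E|c_k|^2\le\big(\|B\|_F^2/(m-1)\big)^k.$$
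\end{lemma}

\begin{proof}
Restrict $M$ and $B$ to the space $H$ of vectors with zero sum, so that $c_k=(-1)^k\tr(\wedge^kM\,\wedge^kB)$. The representations $\wedge^kH$, $0\le k\le m-1$, of the symmetric group are irreducible and pairwise non-isomorphic \cite[Proposition 3.12 and Exercise 4.6]{FH}. By the Schur orthogonality relations, the $c_k$ are orthogonal and
$$\E|c_k|^2=\|\wedge^kB\|_F^2\Big/\binom{m-1}k .$$
The numerator is the $k$-th elementary symmetric function of the $m-1$ squared singular values of $B$ on $H$. Maclaurin's inequality concludes the proof.
\end{proof}

Let $\Pi=I-J_n$ and $A=\Pi Q\Pi/\rho$. Since $P$ fixes the constant vector and $M$ commutes with $\Pi$, we have $f(z)=\det(I-zMA)$. Moreover $\|Q\Pi\|_F^2=\|Q\|_F^2-1$ and $\rho\le1$, so $\|A\|_F^2\le n-1$. Hence
\begin{equation}\label{eq:L2}
\E|f(z)|^2\le(1-|z|^2)^{-1},\qquad|z|<1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:moment}]
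Take $\rho=\|Q\|_{\HS}$ and $s^2=k/(k+1)$. By Jensen's formula and convexity,
$$\prod_{i=2}^{k+1}\frac{s^2|\lambda_i|^2}{\rho^2}\le\exp\int\log|f(sz)|^2\le\int|f(sz)|^2 .$$
The right-hand side has mean at most $k+1$ by \eqref{eq:L2}.
\end{proof}

We will also use the following form of Harnack's inequality.

\begin{lemma}\label{le:harnack}
If $F$ is holomorphic and has no zero on the closed unit disc, and $F(0)=1$, then for $|z|<1$,
$$\big|\log|F(z)|\big|\le\frac2{1-|z|}\log\Big(1+\int|F|^2\Big).$$
\end{lemma}

\begin{proof}
The harmonic function $\log|F|$ has mean zero on the circle. Therefore $\int|\log|F||=2\int\log_+|F|\le\log(1+\int|F|^2)$. The Poisson kernel is at most $2/(1-|z|)$.
\end{proof}

\section{Product decomposition}\label{sec:product}

Let $T$ be a large integer, and set
$$\eta=T^{-10},\qquad\tau=1-1/T .$$
We work in the algebra $\cA=\R[z]/(z^{T+1})$, whose elements we identify with polynomials $w=\sum_{t\le T}w_tz^t$. Let $\cA_0=z\cA$. For $w\in\cA_0$, the series $1/(1-w)$ and $\log(1-w)$ are finite sums in $\cA$. The $\ell^1$ and $\ell^2$ norms of the coefficients satisfy $|ww'|_i\le|w|_1|w'|_i$ for $i=1,2$, and $|w|_1\le\sqrt T|w|_2$ on $\cA_0$.

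For $w\in\cA_0$, define
$$\nu(w)=\min\big\{|s|+\eta^{-1}|e|_1:\ w=sz^k+e,\ s\in\R,\ k\ge1,\ e\in\cA_0\big\}.$$
This gauge is homogeneous, and it is immediate that
\begin{equation}\label{eq:nu}
|w|_1\le\nu(w),\qquad\nu(ww')\le\nu(w)\nu(w'),\qquad\nu(w+w')\le\nu(w)+\eta^{-1}|w'|_1 .
\end{equation}
If $\nu(w)\le1$, then $w$ is nearly a monomial: $|w|_1-\max_t|w_t|\le\eta$.

Let $x_1,\dots,x_n$ be a uniform ordering of $[n]$, independent of $\sigma$. Put $y_m=\sigma(x_m)$, $X_m=\{x_1,\dots,x_m\}$ and $Y_m=\sigma(X_m)$. Let $\cF_m$ be generated by $(x_k,y_k)_{k>m}$, and write $\E_m$ for the conditional expectation. Thus time runs from $m=n$ downwards. Given $\cF_m$, the points $x_m$ and $y_m$ are independent and uniform on $X_m$ and $Y_m$.

Let $\Pi_X$ be the orthogonal projection on the vectors supported on $X$ with zero sum. For $m\ge2$, define the unit vectors
$$u_m=\sqrt{\tfrac m{m-1}}\,\Pi_{X_m}e_{x_m},\qquad v_m=\sqrt{\tfrac m{m-1}}\,\Pi_{Y_m}e_{y_m},$$
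where $(e_x)$ is the canonical basis. Then
\begin{equation}\label{eq:uv}
\E_mu_m=0,\qquad\E_mu_mu_m^\top=\frac{\Pi_{X_m}}{m-1},\qquad\Pi_{X_{m-1}}=\Pi_{X_m}-u_mu_m^\top,
\end{equation}
and likewise for $v_m$. We define $\cF_m$-measurable matrices $W_m$ with entries in $\cA_0$ by $W_n=\tau zA$ and
\begin{equation}\label{eq:rec}
\xi_m=v_m^\top W_mu_m,\qquad W_{m-1}=\Pi_{Y_{m-1}}\Big(W_m+\frac{W_mu_mv_m^\top W_m}{1-\xi_m}\Big)\Pi_{X_{m-1}} .
\end{equation}

\begin{lemma}\label{le:product}
For $1\le m\le n$, we have $f(\tau z)=\det(I-MW_m)\prod_{k>m}(1-\xi_k)$ in $\cA$.
\end{lemma}

\begin{proof}
Drop the index $m$, and mark by a prime the objects with index $m-1$. Since $Mv=u$ and $W=\Pi_YW$, we have $MW=uv^\top W+M\Pi_{Y'}W$. Therefore
$$\det(I-MW)=(1-\xi)\det\big(I-M\Pi_{Y'}W(I-uv^\top W)^{-1}\big).$$
Here $W(I-uv^\top W)^{-1}=W+Wuv^\top W/(1-\xi)$ and $M\Pi_{Y'}=\Pi_{X'}M\Pi_{Y'}$. Moving $\Pi_{X'}$ to the right shows that the last determinant is $\det(I-MW')$.
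\end{proof}

The next proposition is the core of the proof. Set
$$\theta=\frac{\tau^2}{n\rho^2}\sum_{x,y}Q_{xy}^2\one(Q_{xy}\le\rho)\le\tau^2,\qquad g_k(\alpha)=\theta^k\alpha(1-\alpha)^{k-1},\qquad m_0=\lceil\eta^{-10}\kappa n\rceil .$$
For $0<\alpha\le1$,
\begin{equation}\label{eq:g}
g_k(\alpha)\le1/k,\qquad\sum_kg_k(\alpha)\le\min(1,T\alpha).
\end{equation}
From now on, sums and products over $m$ run over $m_0<m\le n$.

\begin{proposition}\label{prop:key}
Assume that $T$ exceeds an absolute constant and that $e^{-T}\le\kappa\le\eta^{12}$. There are events $\Lambda_m\in\cF_m$ and $\cF_{m-1}$-measurable elements $\zeta_m\in\cA_0$, for $m_0<m\le n$, with the following properties.
\begin{enumerate}
\item[(a)] $\E_m\zeta_m=0$, $\nu(\zeta_m)<1$, and $\zeta_m=0$ outside $\Lambda_m$.
\item[(b)] On $\Lambda_m$, for all $1\le k,l\le T$,
$$\big|m\,\E_m\zeta_{m,k}\zeta_{m,l}-\one(k=l)g_k(m/n)\big|\le\eta .$$
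\item[(c)] With probability at least $1-T^C\kappa$, all the $\Lambda_m$ hold and
$$\Big|\log f(\tau z)-\sum_m\log(1-\zeta_m)\Big|_1\le\eta .$$
\end{enumerate}
\end{proposition}

The assumptions give $\eta^{-10}\le m_0\le\eta n$ and $\sum_m1/m\le\log(1/\kappa)\le T$. Hence (a), (b) and \eqref{eq:g} imply, for $|z|=1$,
\begin{equation}\label{eq:QV}
\E_m|\zeta_m(z)|^2\le b_m:=\frac{\min(1,Tm/n)+T^2\eta}m,\qquad\sum_mb_m\le\log T+C .
\end{equation}

\section{Control of the recursion}\label{sec:flow}

This section proves Proposition \ref{prop:key}. We fix $m\ge m_0$ and omit it from the notation when possible. A prime refers to time $m-1$, and $(x,y)=(x_m,y_m)$. Matrices are indexed by $Y\times X$ and extended by zero.

For a matrix or vector $B=\sum_tB_tz^t$ over $\cA_0$, put
$$\|B\|^2=\sum_t\|B_t\|_F^2=\int\|B(z)\|_F^2,\qquad\|B\|_\infty=\max_{|z|=1}\|B(z)\|_F\le\sqrt T\|B\| .$$
Let $\|B\|_4$ be the Schatten $4$-norm of the block matrix $(B_1\ \cdots\ B_T)$. Thus
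$$\|B\|_4^2=\Big\|\int B(z)B(z)^*\Big\|_F,\qquad\max_t\|B_t\|_{\rm op}\le\|B\|_4\le\|B\| .$$
Reduction modulo $z^{T+1}$ can only decrease $\|\cdot\|$. So if $B,\tilde B$ are $\cF_m$-measurable, \eqref{eq:uv} gives
\begin{equation}\label{eq:basic}
\E_m\|Bu\|^2\le\frac{\|B\|^2}{m-1},\qquad\E_m|v^\top Bu|_2^2\le\frac{\|B\|^2}{(m-1)^2},\qquad\E_m\|Buv^\top\tilde B\|^2\le\frac{\|B\|^2\|\tilde B\|_\infty^2}{(m-1)^2},
\end{equation}
together with the transposed bounds.

\subsection{An auxiliary process}

The entries of $W$ may become large on rare events. We therefore compare $W$ with a process $U$ whose increments are bounded by construction. Let $U_n$ have entries $\tau z\rho^{-1}Q_{ab}\one(Q_{ab}\le\rho)$. Given $U=U_m$, set
$$R_a=\sum_b|U_{ab}|_2^2,\qquad S_b=\sum_a|U_{ab}|_2^2 .$$
Let $V$ be obtained from $U$ by setting to zero every entry with $\nu(U_{ab})>1-0.75/T$, every row with $R_a>\eta\sqrt m$, and every column with $S_b>\eta\sqrt m$. Put
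$$p=Vu,\qquad q=v^\top V,\qquad h=pq,\qquad\zeta=v^\top Vu .$$
Then $U'$ is defined as $U+h$ with row $y$ and column $x$ removed. Note that $h$ is centered conditionally on $x$, and also conditionally on $y$. The errors of the comparison are
$$D=W-\Pi_YU\Pi_X,\qquad Z=W-\Pi_YV\Pi_X .$$

Up to the factor $\sqrt{m/(m-1)}$, the vector $q$ is row $y$ of $V$ minus the average row, and similarly for $p$. Hence, for $j=1,2,3$,
\begin{equation}\label{eq:pq}
\|p\|^2,\|q\|^2\le C\eta\sqrt m,\qquad\E_m\|q\|^{2j}\le\frac Cm\sum_aR_a^j,\qquad\E_m\|p\|^{2j}\le\frac Cm\sum_bS_b^j .
\end{equation}
The average of the entries in a row or column of $V$ has $\ell^1$ norm at most $\sqrt{T\eta}\,m^{-1/4}\le\eta^2$. So \eqref{eq:nu} gives
\begin{equation}\label{eq:entries}
\nu(p_a),\ \nu(q_b),\ \nu(\zeta)\le1-0.7/T,\qquad\nu(h_{ab})\le\tau .
\end{equation}

To measure the discarded entries, identify $\cA_0$ with $\R^T$. Let $\chi$ be the convolution of the indicator of $\{\nu>1-0.8/T\}$ with a smooth product density supported on $[-\eta^3,\eta^3]^T$, obtained by rescaling a fixed bump function. Put $\phi(w)=\chi(w)|w|_2^2$. Then $\phi(w)=0$ if $\nu(w)\le1-0.9/T$, and $\phi(w)=|w|_2^2$ if $\nu(w)>1-0.75/T$. The Hessian of $\phi$ is bounded by $T^C$. We claim that
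\begin{equation}\label{eq:phi}
\phi(w+w')\le\phi(w)+\nabla\phi(w)\cdot w'+T^C|w|_2^2|w'|_2^2\qquad\text{if }\nu(w')\le\tau .
\end{equation}
Indeed, if $|w|_1\le\eta^2$, then $\phi(w+w')$, $\phi(w)$ and $\nabla\phi(w)$ all vanish. Otherwise $|w|_2^2\ge\eta^4/T$, and \eqref{eq:phi} follows from Taylor's formula.

To follow the covariances, we use the algebra $\R[z_1,z_2]/(z_1^{T+1},z_2^{T+1})$, again with the norms $|\cdot|_1$ and $|\cdot|_2$. Set
$$[B,\tilde B]=\sum_{a,b}B_{ab}(z_1)\tilde B_{ab}(z_2),\qquad\Gamma=\frac{[U,U]}m,\qquad\Gamma^*=\sum_{k=1}^Tg_k(m/n)(z_1z_2)^k .$$
Note that $|[B,\tilde B]|_2\le\|B\|\|\tilde B\|$. We will control the five quantities
\begin{gather*}
\Psi_1=\kappa+\frac1{m^2}\Big(\kappa n\|U\|^2+\sum_aR_a^3+\sum_bS_b^3\Big),\qquad\Psi_2=\frac1m\sum_{a,b}\phi(U_{ab}),\\
\Psi_3=\frac{\|U\|_4^4}{m^2},\qquad\Psi_4=\frac{\|D\|^2}m,\qquad\Psi_5=|\Gamma-\Gamma^*|_2^2 .
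\end{gather*}
At time $n$ we have $\|U\|^2\le n$, $R_a\le1/\rho$ and $S_b\le\beta/\rho$. Schur's test bounds the squared operator norm of the only non-zero coefficient of $U$ by $\beta/\rho^2$. Consequently,
\begin{equation}\label{eq:init}
\Psi_1\le4\kappa,\qquad\Psi_3,\Psi_4\le\kappa,\qquad\Psi_2=\Psi_5=0\qquad\text{at time }n.
\end{equation}

Call time $m$ \emph{regular} if $\Psi_i\le\eta^{10}$ for all $i$. Set
$$\Xi=\eta^{-2}\Psi_1+\Psi_2+\Psi_3,\qquad\gamma=\gamma_m=\min\big(1,\sqrt{Tm/n}\big)+1/T .$$
At a regular time, $\Xi\le3\eta^8$. The rows and columns discarded from $U$ have total squared norm at most $(\eta^2m)^{-1}m^2\Psi_1$, and the discarded entries at most $m\Psi_2$. Therefore
\begin{equation}\label{eq:UV}
\|U-V\|^2\le m\Xi,\qquad\|V\|_4^4\le Cm^2\Xi,\qquad\|Z\|^2\le2m(\Psi_4+\Xi)\le C\eta^8m .
\end{equation}
Since $\|U(z)\|_F^2=m\Gamma(z,\bar z)$, we also get from \eqref{eq:g} that
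\begin{equation}\label{eq:sup}
\|V\|_\infty^2\le\|U\|_\infty^2\le m|\Gamma|_1\le\gamma^2m,\qquad\|W\|_\infty^2\le C\gamma^2m .
\end{equation}
Finally, let $\hat h(z)=p(z)q(z)$ be the product without reduction modulo $z^{T+1}$. Then $\|\hat h\|^2\le T\|p\|^2\|q\|^2$. Use $2s^2\le s+s^3$ and $\kappa n\ge1$ for the first bound below. For the second, use \eqref{eq:pq} and $(\sum R_a^2)^2\le\|U\|^2\sum R_a^3$, with its analogue for columns. This gives
\begin{equation}\label{eq:fourth}
\sum_aR_a^2+\sum_bS_b^2\le m^2\Psi_1,\qquad\E_m\|\hat h\|^4\le CT^2m\Psi_1 .
\end{equation}

\subsection{One step of the recursion}

We have $\xi=\zeta+v^\top Zu$. Call the step from $m$ to $m-1$ \emph{good} if the event
$$\cG=\{|v^\top Zu|_1\le\eta^2\}$$
holds. On $\cG$, we have $|\xi|_1\le1$.

\begin{lemma}\label{le:step}
If $m>m_0$ is regular, then for $1\le i\le5$,
$$\E_m[\Psi_i'\one_\cG]\le\Big(1+\frac{C\gamma}m\Big)\Psi_i+\frac{T^C}m\sum_{j<i}\Psi_j .$$
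\end{lemma}

It is essential that the coefficient of $\Psi_i$ on the right contains no power of $T$.

\begin{proof}
We write $\E$ for $\E_m$. The indicator is needed only for $i=4$.

\medskip\noindent\emph{Rows and columns ($i=1$).} Let $j\in\{1,3\}$. In any Euclidean space,
$$\|s+t\|^{2j}\le\|s\|^{2j}+2j\|s\|^{2j-2}\langle s,t\rangle+C\|s\|^{2j-2}\|t\|^2+C\|t\|^{2j}.$$
Take for $s$ and $t$ the rows $U_a$ and $h_a$ with column $x$ removed, and multiply by $\one(y\ne a)$. The first term has mean at most
$$(1-1/m)R_a^{j-1}\,\E(R_a-|U_{ax}|_2^2)=(1-1/m)^2R_a^j .$$
By \eqref{eq:basic} and \eqref{eq:sup}, $\E\|h_a\|^2\le C\gamma^2R_a/m$. So the third term has mean at most $C\gamma^2R_a^j/m$.

The second term is centered given $x$, so we may replace $\one(y\ne a)$ by $-\one(y=a)$ in its mean. By the Cauchy--Schwarz inequality, this mean is at most
$$CR_a^{j-1/2}m^{-1/2}(\E\|h_a\|^2)^{1/2}\le C\gamma R_a^j/m .$$
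For the last term, $\|h_a\|\le\|q\|$ by \eqref{eq:entries}, and $\E[\|h\|^2\mid y]\le C\gamma^2\|q\|^2$ by \eqref{eq:sup}. Hence $\E\sum_a\|h_a\|^{2j}\le C\gamma^2m^{-1}\sum_aR_a^j$ by \eqref{eq:pq}. Altogether,
$$\E\sum_a(R_a')^j\le\big((1-1/m)^2+C\gamma/m\big)\sum_aR_a^j .$$
The columns are treated in the same way, and we divide by $(m-1)^2$.

\medskip\noindent\emph{Large entries ($i=2$).} Apply \eqref{eq:phi} to $U_{ab}+h_{ab}$, and sum over $a\ne y$ and all $b\in X$. The linear term is centered given $y$. Also $\E|h_{ab}|_2^2\le TR_aS_b/(m-1)^2$, and
$$\sum_{a,b}|U_{ab}|_2^2R_aS_b\le\sum_aR_a^3+\sum_bS_b^3\le m^2\Psi_1 .$$
Thus $(m-1)\E\Psi_2'\le(m-1)\Psi_2+T^C\Psi_1$.

\medskip\noindent\emph{The Schatten norm ($i=3$).} Consider the real matrices
$$G=\int UU^*,\qquad L=\int U\hat h^*,\qquad N=\int\hat h\hat h^* .$$
A superscript $y$ means that row $y$ and column $y$ are set to zero. Removing columns of a matrix does not increase its Schatten norms, so
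$$\|U'\|_4^4\le\|(G+L+L^\top+N)^y\|_F^2\le\|G^y\|_F^2+4\langle G^y,L\rangle+2\langle G^y,N\rangle+8\|L\|_F^2+2\|N\|_F^2 .$$
The second term is centered given $y$. By \eqref{eq:fourth},
$$\E\|G^y\|_F^2=\Big(1-\frac2m\Big)\|G\|_F^2+\frac1m\sum_aR_a^2\le(m-1)^2\Psi_3+m\Psi_1,\qquad\E\|N\|_F^2\le CT^2m\Psi_1 .$$

Next, $\langle G^y,N\rangle=\int p(z)^*G^yp(z)\,\|q(z)\|_F^2$. Since $G$ is positive semidefinite and $|p_y(z)|\le1$, we have $p(z)^*G^yp(z)\le2p(z)^*Gp(z)+2R_y$. Hence
$$\E\langle G^y,N\rangle\le\frac{2\|V\|_\infty^2}{(m-1)^2}\tr\Big(G\int VV^*\Big)+2\E R_y\|q\|^2\le\frac{C\gamma^2}m\|U\|_4^2\|V\|_4^2+Cm\Psi_1 .$$
Finally, by \eqref{eq:uv}, with $z$ and $w$ running over the unit circle,
$$\E\|L\|_F^2=\frac1{(m-1)^2}\iint\tr\big(V(w)\Pi_XV(z)^*\big)\,\tr\big(U(w)^*U(z)\,V(z)^*\Pi_YV(w)\big).$$
The first trace is at most $\|V\|_\infty^2$ in modulus. To the second we apply the Cauchy--Schwarz inequality and the identity $\iint\|B(w)^*B(z)\|_F^2=\|B\|_4^4$, for $B=U$ and $B=\Pi_YV$. This gives
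$$\E\|L\|_F^2\le C\gamma^2m^{-1}\|U\|_4^2\|V\|_4^2 .$$
Since $\|U\|_4^2\|V\|_4^2\le Cm^2\Xi$, the case $i=3$ follows.

\medskip\noindent\emph{Comparison with $W$ ($i=4$).} Put $\bar V=\Pi_YV\Pi_X$ and $\varphi=\one_\cG\,\xi/(1-\xi)$, so that $|\varphi|_1^2\le T^3\one_\cG|\xi|_2^2$. By \eqref{eq:rec}, on $\cG$ we have $D'=\Pi_{Y'}(D+H_1+H_2)\Pi_{X'}$, where
$$H_1=Zuv^\top W+\bar Vuv^\top Z,\qquad H_2=\varphi\,Wuv^\top W .$$
The matrix $H_1$ is centered given $y$, and $\E\|\Pi_{Y'}D\|^2\le(m-1)\Psi_4$. Therefore
\begin{equation}\label{eq:D}
\E\|D'\|^2\one_\cG\le(m-1)\Psi_4+2\E\langle\Pi_{Y'}D,H_2\rangle+2\E\|H_1\|^2+2\E\|H_2\|^2 .
\end{equation}
By \eqref{eq:basic} and \eqref{eq:sup}, $\E\|H_1\|^2\le C\gamma^2\|Z\|^2/m$. Next,
$$\|H_2\|^2\le CT^4\,\one_\cG|\xi|_2^2\,\big(\|p\|^2+\|Zu\|^2\big)\big(\|q\|^2+\|v^\top Z\|^2\big).$$
We bound the four products using \eqref{eq:pq} and the inequalities
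$$\E[|\zeta|_2^2\mid x]\le\frac{\|p\|^2}{m-1},\qquad\E[|\zeta|_2^2\mid y]\le\frac{\|q\|^2}{m-1}.$$
The first product satisfies
$$\E|\xi|_2^2\|p\|^2\|q\|^2\le\E|\zeta|_2^2\big(\|p\|^4+\|q\|^4\big)+C\eta^2m\,\E|v^\top Zu|_2^2\le C\Psi_1+C\eta^2\|Z\|^2/m .$$
On $\cG$ we have $|\xi|_2^2\le2|\zeta|_2^2+2\eta^4$. Thus $\E[\one_\cG|\xi|_2^2\|q\|^2\mid x]\le C\eta^2$, and symmetrically with $p$ and $y$. So both mixed products have mean at most $C\eta^2\|Z\|^2/m$. The last product has mean at most $\|Z\|^4/(m-1)^2\le C\eta^8\|Z\|^2/m$. Hence
$$\E\|H_2\|^2\le CT^4\big(\Psi_1+\eta^2\|Z\|^2/m\big).$$

The scalar product in \eqref{eq:D} is a sum of at most $T^3$ terms
$$\varphi_l\cdot v^\top W_kD_{j+k+l}^\top\Pi_{Y'}W_ju,$$
where the subscripts denote coefficients. Let $\omega=\max_t\|W_t\|_{\rm op}\le\|V\|_4+\|Z\|$. Averaging over $x$ and then over $y$, the second factor has second moment at most $\omega^4\|D\|^2/(m-1)^2$. Also $\E\varphi_l^2\le CT^3/m$. Hence
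$$\big|\E\langle\Pi_{Y'}D,H_2\rangle\big|\le CT^{9/2}\frac{\omega^2}m\sqrt{\Psi_4}\le\frac{\Psi_4}T+CT^{10}\frac{\omega^4}{m^2}\le\frac{\Psi_4}T+CT^{10}\Big(\Xi+\eta^8\frac{\|Z\|^2}m\Big).$$
We insert these bounds in \eqref{eq:D}. Since $\|Z\|^2/m\le2(\Psi_4+\Xi)$ and $T^{10}\eta^2\le1/T\le\gamma$, the case $i=4$ follows.

\medskip\noindent\emph{The covariance ($i=5$).} Error terms are measured in $|\cdot|_2$. Let $\partial B$ be the part of $B$ lying in row $y$ or column $x$. Then
\begin{equation}\label{eq:Gamma}
(m-1)\Gamma'=[U+h,U+h]-[\partial U+\partial h,\partial U+\partial h].
\end{equation}
The terms $[U,h]$ and $[h,U]$ are centered, and
$$\E[h,h]=\frac{[V\Pi_X,V]}{m-1}\cdot\frac{[\Pi_YV,V]}{m-1}.$$
We have $[U,U]-[V,V]=[U-V,U-V]$, because $V$ and $U-V$ have disjoint supports. Inserting $\Pi_X$ or $\Pi_Y$ changes each coefficient of $[V,V]$ by at most $\|V\|_4^2$. Moreover $|\Gamma|_2/m\le\Psi_1$. By \eqref{eq:UV}, it follows that
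$$\E[h,h]=\Gamma^2+O(T^C\sqrt\Xi).$$
For the boundary terms, $\E[\partial U,\partial U]=(2-1/m)\Gamma$ and $\E\|\partial U\|^2\le C$. Also, by \eqref{eq:pq} and \eqref{eq:fourth},
$$\E\|\partial h\|^2\le T\,\E\big(|p_y|_2^2\|q\|^2+\|p\|^2|q_x|_2^2\big)\le\frac{CT}m\E\big(R_y\|q\|^2+S_x\|p\|^2\big)\le CT\Psi_1 .$$
Therefore
\begin{equation}\label{eq:logistic}
\E\Gamma'=\Gamma+\frac1{m-1}\Big(\Gamma^2-\Gamma+O(T^C\sqrt\Xi)\Big).
\end{equation}

The series $g(\alpha)=\alpha s/(1-(1-\alpha)s)$, with $s=\theta z_1z_2$, equals $\Gamma^*$ at $\alpha=m/n$. It solves $\alpha\,dg/d\alpha=g-g^2$, and $|d^2g/d\alpha^2|_1\le CT^2$. By Taylor's formula and \eqref{eq:g}, $\Gamma^*$ satisfies \eqref{eq:logistic} with an error $O(T^2/n)$ inside the bracket. Recall that $1/n\le\kappa\le\sqrt\Xi$ and $|\Gamma+\Gamma^*|_1\le C\gamma$. Subtracting the two equations, we get
$$|\E\Gamma'-(\Gamma^*)'|_2\le\Big(1-\frac1m+\frac{C\gamma}m\Big)\sqrt{\Psi_5}+\frac{T^C\sqrt\Xi}m .$$
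By $(s+t)^2\le(1+1/m)s^2+(m+1)t^2$, the square of this is at most $(1+C\gamma/m)\Psi_5+T^C\Xi/m$.

It remains to bound the variance of $\Gamma'$. By \eqref{eq:Gamma}, it is at most
$$Cm^{-2}\,\E\big(|[U,h]|_2^2+\|h\|^4+\|\partial U\|^4\big).$$
The last two terms have mean at most $CT^2m\Psi_1$ by \eqref{eq:fourth}. Each coefficient of $[U,h]$ is a sum of at most $T$ terms $v^\top V_kU_l^\top V_ju$. Each of these has second moment at most $\|V\|_4^4\|U\|^2/(m-1)^2\le Cm\Xi$. So the variance is at most $T^C\Xi/m$, which completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

Let $\Psi=\sum_{i=1}^5T^{-K(i-1)}\Psi_i$, where $K$ is a large absolute constant. Since $\gamma\ge1/T$, Lemma \ref{le:step} gives
$$\E_m[\Psi'\one_\cG]\le(1+C\gamma_m/m)\Psi$$
at every regular time $m>m_0$. Moreover $\sum_m\gamma_m/m\le\log T+C$, so $\prod_m(1+C\gamma_m/m)\le T^C$.

For $m\ge m_0$, let $\Lambda_m$ be the event that the times $n,\dots,m$ are regular and the steps between them are good. Divide $\Psi$ at time $m$ by $\prod_{k>m}(1+C\gamma_k/k)$. Freeze this process at the first irregular time, and set it to zero if a step which is not good occurs before. The result is a non-negative supermartingale, whose initial value is at most $C\kappa$ by \eqref{eq:init}. Thus
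\begin{equation}\label{eq:EPsi}
\E[\Psi\text{ at time }m;\,\Lambda_m]\le T^C\kappa .
\end{equation}
At an irregular time $\Psi\ge T^{-C}$, so the process is frozen with probability at most $T^C\kappa$.

Set
$$\zeta_m=\one_{\Lambda_m}v^\top Vu,\qquad\Delta_m=\one_{\Lambda_m}v^\top Zu .$$
Both are martingale differences. By \eqref{eq:basic}, \eqref{eq:UV} and \eqref{eq:EPsi},
\begin{equation}\label{eq:Delta}
\E\Big|\sum_m\Delta_m\Big|_2^2=\E\sum_m|\Delta_m|_2^2\le T^C\kappa\sum_m\frac1m\le T^C\kappa .
\end{equation}
By Markov's inequality, the process is set to zero with probability at most $T^C\kappa$. We conclude that $\Pp(\Lambda_{m_0})\ge1-T^C\kappa$.

Property (a) follows from \eqref{eq:entries}. On $\Lambda_m$, by \eqref{eq:uv} and \eqref{eq:UV},
$$m\,\E_m\zeta_{m,k}\zeta_{m,l}=\frac m{(m-1)^2}\tr\big(\Pi_YV_k\Pi_XV_l^\top\big)=\frac1m\tr\big(U_kU_l^\top\big)+O(\eta^4).$$
Since $\Psi_5\le\eta^{10}$, this proves (b). In particular, \eqref{eq:QV} is available.

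We turn to (c). Write $\det(I-MW_{m_0})=1-\xi_*$ in $\cA$. Given $\cF_{m_0}$, the map $\sigma$ is a uniform bijection from $X_{m_0}$ to $Y_{m_0}$. On $\Lambda_{m_0}$, we have $\|W_{m_0}\|_\infty^2\le(m_0-1)/2$ by \eqref{eq:sup}. We apply Lemma \ref{le:schur} to $W_{m_0}(z)$ for each $|z|=1$, and integrate over $z$. On $\Lambda_{m_0}$, this gives
$$\E_{m_0}|\xi_*|_2^2\le\frac{2\|W_{m_0}\|^2}{m_0-1}\le C\Big(\frac{m_0}{\kappa n}\Psi_1+\Psi_4\Big)\le T^C\Psi .$$
Next, $|\zeta_m|_2\le1$ and \eqref{eq:QV} imply $\E\exp\sum_m|\zeta_m|_2^2\le CT^2$. Recall that $e^{-T}\le\kappa$. By Markov's inequality, \eqref{eq:EPsi} and \eqref{eq:Delta}, the following holds with probability at least $1-T^C\kappa$: the event $\Lambda_{m_0}$ occurs, and
$$|\xi_*|_2^2+\Big|\sum_m\Delta_m\Big|_2^2+\sum_m|\Delta_m|_2^2\le\eta^4,\qquad\sum_m|\zeta_m|_2^2\le2T .$$
On this event $\xi_m=\zeta_m+\Delta_m$ and $|\zeta_m|_1+|\Delta_m|_1\le1$. Expanding the logarithms, we find
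$$\big|\log(1-\xi_m)-\log(1-\zeta_m)+\Delta_m\big|_1\le T|\Delta_m|_1\big(|\zeta_m|_1+|\Delta_m|_1\big).$$
We sum over $m$ and use the Cauchy--Schwarz inequality and Lemma \ref{le:product}. The total error in (c) is at most $CT^{5/2}\eta^2\le\eta$. \qed

\section{Proof of Theorem \ref{th:main}}\label{sec:end}

\subsection{The upper bound}

Let $T=\lceil C_1\eps^{-2}\log(1/\kappa)\rceil$, with $C_1$ a large absolute constant. We may assume that $\kappa\le\eta^{12}$, since otherwise the claimed bound exceeds one. Let $e=\log f(\tau z)-\sum_m\log(1-\zeta_m)\in\cA_0$, and consider the entire function
$$F(z)=\exp(e(z))\prod_m(1-\zeta_m(z)).$$
It has no zero in the closed unit disc. Its Taylor coefficients agree with those of $f(\tau z)$ up to degree $T$.

By \eqref{eq:L2} and \eqref{eq:QV}, both $\int|f(\tau z)|^2$ and $\int\prod_m|1-\zeta_m(z)|^2$ have mean at most $CT$. With Proposition \ref{prop:key}(c), it follows that $\int|f(\tau z)|^2$ and $\int|F|^2$ are at most $1/\kappa$, except with probability $T^C\kappa$. On this event, for $|z|\le1-\eps/4$, Lemma \ref{le:harnack} and the Cauchy--Schwarz inequality give
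$$|F(z)|\ge(1+1/\kappa)^{-8/\eps},\qquad|f(\tau z)-F(z)|\le4(\kappa\eps)^{-1/2}e^{-\eps T/4}.$$
If $C_1$ is large, the second bound is smaller than the first. Thus $f$ has no zero in the closed disc of radius $\tau(1-\eps/4)\ge1/(1+\eps)$. This means that $|\lambda_2|<(1+\eps)\rho$. \qed

\subsection{The lower bound}

We may assume that $\kappa$ is below an absolute constant. Let $T=\lfloor\kappa^{-c_2}\rfloor$, where $c_2$ is so small that Proposition \ref{prop:key} applies and its failure probability is at most $1/T$. Then $\sum_m1/m\le C\log T$. Since $\rho=\|Q\|_{\HS}$, we have $\theta\ge\tau^2(1-\kappa)$, and so $\theta^T\ge c$. Let $\pi$ be the projection of $\cA_0$ on the degrees $\sqrt T<t\le T$. We will show that
\begin{equation}\label{eq:goal}
\Pp\big(|\pi\log f(\tau z)|_2\ge1/2\big)\ge1-CT^{-c}.
\end{equation}

\medskip\noindent\emph{Step 1: expansion of the logarithm.} Let $w\in\cA_0$ with $\nu(w)\le1$. As $w$ is nearly a monomial,
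\begin{equation}\label{eq:mono}
|w_kw_l|\le\eta|w|_2\qquad(k\ne l).
\end{equation}
For the same reason, when $j\ge3$,
$$\Big|w^j-\sum_kw_k^jz^{jk}\Big|_1\le|w|_1^j-\max_k|w_k|^j\le j\eta|w|_1^2 .$$
Setting $\psi(w)=\sum_k\sum_{j\ge2}w_k^jz^{jk}/j\in\cA_0$, we obtain
$$\Big|\log(1-w)+w+\psi(w)+\sum_{k<l}w_kw_lz^{k+l}\Big|_1\le T^2\eta|w|_2^2 .$$
Write $\psi_m=\psi(\zeta_m)$. For $k\ne l$, the product $\zeta_{m,k}\zeta_{m,l}$ has conditional mean at most $\eta/m$ in modulus. By \eqref{eq:mono}, its conditional second moment is at most $\eta^2b_m$. Hence $\E|\sum_m\zeta_{m,k}\zeta_{m,l}|\le C\eta\log T$, and
\begin{equation}\label{eq:step1}
\E\Big|\sum_m\big(\log(1-\zeta_m)+\zeta_m+\psi_m\big)\Big|_1\le CT^3\eta .
\end{equation}

\medskip\noindent\emph{Step 2: the increments are almost orthogonal.} Let $\Sigma_m=\sum_{k>m}\pi(\zeta_k+\psi_k)$, which is $\cF_m$-measurable. We have
$$|\psi_{m,t}|\le\sum_{k\mid t,\,k<t}\frac kt\,\zeta_{m,k}^2 .$$
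By Proposition \ref{prop:key}(b) and \eqref{eq:g}, $\E_m\zeta_{m,k}^2\le2/(km)$. An integer $t$ has at most $Ct^{1/4}$ divisors, so $\E_m|\psi_{m,t}|\le Ct^{-3/4}/m$. It follows that
\begin{equation}\label{eq:drift}
\Big(\sum_{\sqrt T<t\le T}\big(\E_m|\psi_{m,t}|\big)^2\Big)^{1/2}\le\frac{CT^{-1/8}}m .
\end{equation}
Also $|\zeta_m+\psi_m|_2\le C(\log T)|\zeta_m|_2$. Splitting $\Sigma_m$ into a martingale and a drift, we deduce from \eqref{eq:QV} and \eqref{eq:drift} that $\E|\Sigma_m|_2^2\le C\log^3T$ for all $m$. Now expand
$$|\Sigma_{m_0}|_2^2=\sum_m|\pi(\zeta_m+\psi_m)|_2^2+2\sum_m\langle\Sigma_m,\zeta_m\rangle+2\sum_m\langle\Sigma_m,\psi_m\rangle .$$
By Proposition \ref{prop:key}(b), the conditional covariance matrix of $\pi\zeta_m$ has norm at most $2T^{-1/2}/m$. So the second sum, which is a martingale, has $L^2$ norm at most $CT^{-1/4}\log^2T$. By \eqref{eq:drift}, the third sum has $L^1$ norm at most $CT^{-1/8}\log^{5/2}T$. In the first sum, \eqref{eq:mono} gives $\sum_t|\zeta_{m,t}\psi_{m,t}|\le T^{3/2}\eta|\zeta_m|_2^2$. By Markov's inequality, we conclude that
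\begin{equation}\label{eq:step2}
\Pp\Big(|\Sigma_{m_0}|_2^2\ge\sum_m|\pi\zeta_m|_2^2-1\Big)\ge1-CT^{-1/10}.
\end{equation}

\medskip\noindent\emph{Step 3: the quadratic variation is large.} For $t\le T$, comparison with an integral gives
$$\sum_m\frac{g_t(m/n)}m\ge\theta^T\int_{(m_0+1)/n}^1(1-\alpha)^{t-1}\,d\alpha\ge c\Big(\frac1t-2\eta\Big).$$
Therefore $\sum_m\E_m|\pi\zeta_m|_2^2\ge c\log T$ when all the $\Lambda_m$ hold. Since $e^{-s}\le1-s/2$ on $[0,1]$,
$$\E\exp\sum_m\Big(\tfrac12\E_m|\pi\zeta_m|_2^2-|\pi\zeta_m|_2^2\Big)\le1 .$$
Hence $\sum_m|\pi\zeta_m|_2^2\ge2$ with probability at least $1-CT^{-c}$. Together with \eqref{eq:step1}, \eqref{eq:step2} and Proposition \ref{prop:key}(c), this proves \eqref{eq:goal}.

\medskip
The coefficient of $z^t$ in $\log f(\tau z)$ is $-t^{-1}\tau^t\sum_{i\ge2}(\lambda_i/\rho)^t$, and $\sum_{t>\sqrt T}t^{-2}<1/4$. On the event in \eqref{eq:goal}, there is therefore some $t>\sqrt T$ with
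$$1\le\Big|\sum_{i\ge2}(\lambda_i/\rho)^t\Big|\le\operatorname{rank}(Q)\,(|\lambda_2|/\rho)^t .$$
It follows that $|\lambda_2|/\rho\ge1-T^{-1/2}\log(\operatorname{rank}Q)\ge1-\kappa^c\log n$. \qed

\section{Proof of Theorem \ref{th:iff} and of the corollaries}

\subsection{Proof of Theorem \ref{th:iff}}

If (ii) holds, apply Theorem \ref{th:main}(i) with $\min(1,(1+\eps)\rho)$ in place of $\rho$. Then $\kappa\to0$, and (i) follows.

Conversely, suppose that along a subsequence the set $\mathcal H=\{(y,x):Q_{yx}>(1+\eps)\rho\}$ has at least $c_3n$ elements, for some $\eps,c_3>0$. Note that $|\mathcal H|\le n$. The number of pairs in $\mathcal H$ with $\sigma(x)=y$ has mean at least $c_3$ and second moment at most $3$. So such a pair exists with probability at least $c_3^2/3$.

Fix $(y,x)\in\mathcal H$ and condition on $\sigma(x)=y$. Define $u,v,X',Y'$ as in Section \ref{sec:product}, with $m=n$ and $(x_n,y_n)=(x,y)$. For $n$ large, $z_0=1/(v^\top Au)$ lies in $(0,(1+\eps/2)^{-1}]$. Put
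$$A'=\Pi_{Y'}A\Pi_{X'},\qquad B=\Pi_{Y'}Auv^\top A\Pi_{X'} .$$
The matrix $B$ has rank at most one, and $\|B\|_F\le\rho^{-2}$. The computation in Lemma \ref{le:product} gives, for $z\ne z_0$,
$$f(z)=(1-z/z_0)\det\Big(I-zMA'-\frac{z^2}{1-z/z_0}MB\Big).$$
The function $\ell(s)=\det(I-M(z_0A'+sB))$ is affine in $s$. Letting $z\to z_0$, we find $f(z_0)=z_0^2(\ell(s)-\ell(0))/s$ for every $s\ne0$. Take $s=n^{1/3}$. By Lemma \ref{le:schur}, $\ell(0)$ and $\ell(s)$ have bounded conditional second moments. So $|f(z_0)|\le n^{-1/4}$ with conditional probability $1-O(n^{-1/6})$, uniformly in $(y,x)$.

We take a union bound over $\mathcal H$, in which each conditioning event has probability $1/n$. With probability at least $c_3^2/3-o(1)$, we then have $|f(z_0)|\le n^{-1/4}$ for some $|z_0|\le(1+\eps/2)^{-1}$. By \eqref{eq:L2}, $\int|f(z/(1+\eps/4))|^2\le\log n$ with probability $1-o(1)$. When both events hold and $n$ is large, Lemma \ref{le:harnack} forces $f$ to vanish at a point of modulus at most $(1+\eps/4)^{-1}$. Hence (i) fails. \qed

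\subsection{Proof of Corollary \ref{cor:BQZ}}

Each row of $Q$ has at most $d$ non-zero entries, so $\rho^2\ge1/d$. The entries larger than $\rho$ lie in fewer than $n^{1-\delta}$ columns, and the squared entries of a column sum to at most one. Hence $1/n\le\kappa\le2dn^{-\delta}\le2n^{\delta'-\delta}$. Apply Theorem \ref{th:main} with $\eps=n^{-c_1}$ and $c_1$ small. \qed

\subsection{Proof of Corollary \ref{cor:graphs}}

In (a), $\|Q\|_{\HS}=r^{-1/2}\ge1/r$, so $\kappa=r/n$ and Theorem \ref{th:main} gives all the claims. If $P$ is uniform, it has the law of $MP$ with $M$ independent of $P$, and we condition on $P$.

In (b), $P$ again has the law of $MP$. We apply Theorem \ref{th:main} conditionally on $P$, with the parameter $\tilde\rho=\|P\|_{\HS}$. The difference
$$\tilde\rho^2-\rho^2=\frac1n\sum_{i\ne j}p_ip_j\tr(M_iM_j^\top)$$
is non-negative, and its mean is at most $1/n\le\rho^2r/n$. Since $\tilde\rho\ge\max_ip_i$, an entry larger than $\tilde\rho$ is shared by at least two of the $M_i$. Thus
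$$\E\sum_{x,y}P_{xy}^2\one(P_{xy}>\tilde\rho)\le\sum_{i\ne j}(p_i^2+p_ip_j)\le r\rho^2+1 .$$
It follows that $\E\kappa\le3r/n\le3n^{-\delta}$, and we conclude by Markov's inequality.

In (c), label the outgoing half-edges by $[n]$, and do the same for the incoming ones. Let $\sigma$ match the former to the latter. Put $E_{yi}=1$ if the incoming half-edge $y$ is attached to $i$, and $F_{ix}=1/d_i^+$ if the outgoing half-edge $x$ is attached to $i$. All other entries of $E$ and $F$ are zero. The walk has transition matrix $FME$, whose non-zero eigenvalues are those of $MQ$ with $Q=EF$.

This matrix $Q$ is stochastic and $\|Q\|_{\HS}=\rho$. Its entries are at most $1/\min_id_i^+\le\rho$, and $\beta=\max_id_i^-/d_i^+\le\rho\,d_{\max}$. Hence $\kappa\le d_{\max}^2/n\le n^{-2\delta}$, and Theorem \ref{th:main} applies. \qed

\end{document}
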